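\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fz}{{\mathfrak z}}
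\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\face}{face}

\title[Triangulations of polylogarithmic dilates]{Slicing Lattice Polytopes:
Regular Unimodular Triangulations of Polylogarithmic Dilates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Knudsen, Mumford and Waterman, every lattice polytope has a
dilate which admits a regular unimodular triangulation. The published bound
for the dilation factor is doubly exponential in the volume~$\mu$ of the
polytope. We prove that, in each fixed dimension $d\geq3$, a factor
$O\bigl((\log\mu)^{d-2}(\log\log\mu)^{d-1}\bigr)$ is enough. The proof
attaches to each simplex a rational slicing space, and lowers the dimension of
all these spaces by one at the cost of a logarithmic dilation. We deduce
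polylogarithmic bounds for the generators in a unimodular triangulation of a
cone, and for the extra ramification needed in semistable reduction.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

Let $\fp\subset\R^d$ be a lattice polytope of normalized volume $\mu$. Lattice
points are easiest to understand in unimodular simplices, and one would like to
cut $\fp$ into such simplices. When this can be done, the Ehrhart polynomial of
$\fp$ is read off from the numbers of faces of the triangulation \cite{BM}. If
the triangulation is moreover \emph{regular}, that is, given by the domains of
linearity of a convex function, it yields a squarefree initial ideal
\cite{Sturmfels} and a projective crepant resolution.

For $d\geq3$ such a triangulation need not exist, and there are two classical
remedies. The first is to allow signs. Barvinok \cite{Bar94} writes a simplicial
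cone of fixed dimension as a signed sum of unimodular cones, whose number is
polynomial in the logarithm of the index. The second is to dilate. Knudsen,
Mumford and Waterman \cite{KKMS} proved that $c\fp$ has a regular unimodular
triangulation for some integer $c\geq1$; this is the combinatorial core of the
semistable reduction theorem. The known costs of the two remedies are very
different. Haase, Paffenholz, Piechnik and Santos \cite{HPPS} gave the first
explicit dilation factor,
$$
c=(d+1)!^{\,\mu!\,(d+1)^{(d+1)^2\mu}},
$$
and we know of no better general bound in the literature for regular
triangulations. We show that the cost of dilating is polylogarithmic too.

\medbreak
Our results are the following, for fixed $d\geq3$.
\begin{enumerate}[1.]
\item The polytope $c\fp$ has a regular unimodular triangulation for some
$$
c\leq C_d\,(\log\mu)^{d-2}(\log\log\mu)^{d-1}\qquad(\mu\geq16).
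$$
The same holds for any complex of lattice simplices, where $\mu$ bounds the
volume of each simplex and their number plays no role,
Theorem~\ref{th:main}.
\item A simplicial cone of index $\mu$ has a regular unimodular triangulation
whose generators have polylogarithmic length, Corollary~\ref{cor:cones}.
\item A degeneration with normal crossings, whose multiplicities have least
common multiple $\mu$, has a semistable model after a base change of order
$\mu(\log\mu)^{O(1)}$, Corollary~\ref{cor:semistable}.
\end{enumerate}

Our guide is the interpolation which underlies the intermediate sums of
Barvinok \cite{Bar06} and of Baldoni, Berline, K\"oppe and Vergne \cite{BBKV}.
There a rational subspace $L$ is fixed, the directions along $L$ are treated as
continuous, and the directions across $L$ as discrete. We attach to each simplex
a \emph{slicing space} $L$ across which the simplex is small. At the start $L$
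is the whole space. When $L=\{0\}$, the simplex has small volume. As in
\cite{BBKV}, we first reduce to the case where $L$ is in special position with
respect to the simplex; for us this means that $L$ is spanned by edges.

The heart of the article is the treatment of this case,
Theorem~\ref{th:cayley}. We put convex weights on $O(\log\mu)$ layers of
parallel slices, in such a way that the sublevel sets on neighboring slices have
comparable shapes. The flatness theorem then gives each cell a new thin
direction, which lowers $\dim L$. A sequence of shells, obtained by repeatedly
taking the convex hull of the interior lattice points, separates these layers
from the boundary. The boundary is therefore not subdivided, and the
construction can be carried out in many simplices at once.

Several ingredients are borrowed. Working in the disjoint stars of suitable
faces, and subdividing polytopes of Cayley type, go back to \cite{KKMS} and are
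developed in \cite{HPPS,ALT,Liu}. Pulling back a triangulation of a projection
is a device from \cite{AK}. The theorem of \cite{KKMS} itself is used at the
end, for simplices of bounded volume.

More is known if regularity is not required. In dimension three, $c=4$ works
\cite{KS}, as does every $c\geq6$ \cite{SZ}; the authors of \cite{SZ} point out
that they cannot guarantee regularity in general. Bruns and Gubeladze \cite{BG}
obtain unimodular covers with a factor depending only on $d$. Liu \cite{Liu}
proves that all sufficiently large dilates of a given polytope have unimodular
triangulations. For triangulations of cones, Bruns and von Thaden \cite{BvT}
bound the length of the generators by a quasi-polynomial function of the index,
and von Thaden \cite{vT} by a polynomial one.

This article gives upper bounds only. It produces one good factor $c$, rather
than all large ones, and we do not estimate the constant $C_d$.

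\section{Notation and basic facts}

Logarithms are in base $2$. Volumes are normalized so that a unimodular simplex
has volume $1$.

\subsection{Lattice complexes and projective subdivisions}

For a lattice polytope $\fz$, let $V_\fz$ be the vector space parallel to $\fz$.
It carries a lattice $\Lambda_\fz$. If $L\subseteq V_\fz$ is a rational
subspace, we put $\Lambda_L=\Lambda_\fz\cap L$. A linear form on $L$ is
\emph{integral} if it takes integer values on $\Lambda_L$. Such a form extends
to an integral form on $V_\fz$.

A \emph{lattice complex} $X$ is a finite family of lattice simplices, glued
along faces by affine isomorphisms which preserve the lattices, in such a way
that distinct faces of one simplex are never identified. Dilating all the
simplices gives the complex $cX$. A polyhedral subdivision of $X$ is
\emph{projective} if there is a continuous function on $X$ which, on each
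simplex, is convex and has the cells of the subdivision as its domains of
linearity. For a single polytope we say \emph{regular}. A projective subdivision
of a projective subdivision is projective. Similarly, a projective subdivision
of a regular triangulation of a polytope is regular.

We always obtain subdivisions in the following standard way, see
\cite[Section~2.3]{DRS}. Let $\CS$ be a projective subdivision, let $M$ be a
finite set which contains its vertices, and let $w\colon M\to\R$. To
\emph{refine $\CS$ by the weights $w$} is to replace each cell $\fz$ by the
projections of the lower faces of
$$
\conv\{(x,w(x)) : x\in M\cap\fz\}.
$$
The result is a projective subdivision. Generic weights on the vertices give a
triangulation with no new vertex. Stellar subdivisions are also of this form.

If $\dim X\leq d$, the barycentric subdivision of $(d+1)!\,X$ is a projective
lattice triangulation, and it is a simplicial complex in the usual sense. It is
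\emph{colored}: sending the barycenter of each $i$-dimensional face to the
$i$-th vertex of a fixed $d$-simplex $\Delta$ defines a simplicial map $\chi$ to
$\Delta$, which is injective on every simplex.

\subsection{Slicing spaces}

Let $\fs$ be a lattice simplex of dimension at most $d$, with vertices $v_i$,
and let $L\subseteq V_\fs$ be a rational subspace. The \emph{width} of a linear
form on $\fs$ is its maximum on $\fs-\fs$.

\begin{definition}
The \emph{height} $\hgt(\fs,L)$ is the least $H\geq1$ such that $L$ is spanned
by vectors $\sum_it_iv_i$ with $t_i\in\Z$, $\sum_it_i=0$ and $|t_i|\leq H$.

The \emph{breadth} $\br(\fs,L)$ is the least $B\geq1$ such that
$L^\perp\subseteq V_\fs^*$ is spanned by integral forms of width at most $B$ on
$\fs$.
\end{definition}

The height is invariant under dilation. If $\fs'\subseteq c\fs$ has the same
dimension as $\fs$, then $\br(\fs',L)\leq c\br(\fs,L)$. If $\dim\fs=d$ and
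$\br(\fs,\{0\})\leq B$, then $\fs$ has volume at most $d!\,B^d$.

There is a smallest face $\ff$ of $\fs$ such that $L\subseteq V_\ff$, provided
$L\neq\{0\}$. We call it the \emph{support} of $L$. The height of $L$ is the
same in all simplices which have $\ff$ as a face. A vector $\sum t_iv_i$ with
$\sum t_i=0$ lies in $\fs-\fs$ if and only if $\sum|t_i|\leq2$. Hence
\begin{equation}\label{eq:support}
(\fs-\fs)\cap L=(\ff-\ff)\cap L.
\end{equation}

\begin{lemma}\label{lem:height}
\begin{enumerate}[\rm(a)]
\item Suppose that the images modulo $L$ of the vertices of $\fs$ lie in a
simplex, with barycentric coordinates in $\frac1N\Z$. Then $\hgt(\fs,L)$ is
bounded in terms of $d$ and $N$.
\item Suppose that $\fs'\subseteq\fs$ has the same dimension as $\fs$, and that
its vertices have barycentric coordinates in $\frac1N\Z$. Then $\hgt(\fs',L)$ is
bounded in terms of $d$, $N$ and $\hgt(\fs,L)$.
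\item $\hgt(\fs,L\cap L')$ is bounded in terms of $d$, $\hgt(\fs,L)$ and
$\hgt(\fs,L')$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case there are only finitely many possibilities for the subspace, when
it is written in barycentric coordinates. For (a), note that in these
coordinates $L$ is the space of affine dependencies among the images of the
vertices.
\end{proof}

\subsection{Thin polytopes}

The \emph{lattice width} of a convex set $S\subset L$ is the infimum of the
widths on $S$ of the nonzero integral forms on $L$. We use Khinchin's
\emph{flatness theorem}: a convex body in $L$ with no point of $\Lambda_L$ in
its interior has lattice width bounded in terms of $\dim L$; see
\cite[Chapter~VII]{BarBook}.

\begin{definition}
Let $L\subseteq V_\fz$. The polytope $\fz$ is \emph{$A$-thin} along $L$ if there
is a nonzero integral form $\ell$ on $L$ such that $|\ell|\leq A$ on
$(\fz-\fz)\cap L$.
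\end{definition}

A thin direction lets us shrink the slicing space.

\begin{lemma}\label{lem:cut}
Let $\ell_1,\dots,\ell_p$ be integral forms on $L$ such that $|\ell_i|\leq A$ on
$(\fs-\fs)\cap L$, where $A\geq1$. Let $L'\subseteq L$ be their common kernel.
Then
$$
\br(\fs,L')\leq A+d\br(\fs,L).
$$
If $p=1$, then also $\hgt(\fs,L')\leq(d+1)A\hgt(\fs,L)^2$.
\end{lemma}

\begin{proof}
Let $\pi_1,\pi_2,\dots$ be a basis of $L^\perp$ made of integral forms of width
at most $\br(\fs,L)$. Extend $\ell_i$ to an integral form $\ell$ on $V_\fs$. By
the Hahn--Banach theorem, $\ell_i$ also extends to a real form $\ell'$ of width
at most $A$ on $\fs$. Write $\ell-\ell'=\sum a_j\pi_j$. Then
$$
\ell-\sum\lfloor a_j\rfloor\pi_j=\ell'+\sum(a_j-\lfloor a_j\rfloor)\pi_j
$$
is an integral extension of $\ell_i$ of width at most $A+d\br(\fs,L)$. These
extensions and the $\pi_j$ span $L'^\perp$.

Let $p=1$ and $\ell_1\neq0$, and put $H=\hgt(\fs,L)$. The vectors $u$ which span
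$L$ in the definition of the height lie in $\Lambda_L$ and in
$\frac12(d+1)H(\fs-\fs)$. So $\ell_1(u)$ is an integer of absolute value at most
$\frac12(d+1)HA$. The vectors $\ell_1(u)u'-\ell_1(u')u$ span $L'$.
\end{proof}

\section{Where the slicing space is spanned by edges}\label{sec:cayley}

In this section $\ff$ is a lattice simplex of dimension at most $d$. Its
vertices are divided into $r$ groups, which span faces $\fa_1,\dots,\fa_r$ of
positive dimension, and
$$
L=V_{\fa_1}\oplus\dots\oplus V_{\fa_r}.
$$
We put $c_d=4(d+1)(2d)!$.

\begin{theorem}[Thin triangulation]\label{th:cayley}
There is a constant $A$, depending only on $d$, with the following property.
Suppose that $\ff$ has volume at most $\mu$, where $\mu\geq2$. If $r\geq2$, let
$c=c_d2^m$, where $m$ is an integer with $2^m\geq8d\log\mu$. If $r=1$, let $c$
be any positive integer. Then $c\ff$ has a regular lattice triangulation such
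that
\begin{enumerate}[\rm(1)]
\item every vertex is a vertex of $c\ff$ or lies in its relative interior;
\item every maximal simplex $\fs$ is $A$-thin along $L$ and satisfies
$\hgt(\fs,L)\leq A$.
\end{enumerate}
\end{theorem}

If $r=1$, then $L=V_\ff$ has height $1$ in every maximal simplex. We insert all
the interior lattice points of $c\ff$ by stellar subdivisions, and the flatness
theorem gives (2). From now on $r\geq2$. In this section, ``bounded'' means
bounded in terms of $d$.

\subsection{Slices and their interior hulls}

Choose a vertex $v_j$ in each group, and replace $\fa_j$ by $\fa_j-v_j\subset L$.
The edges of the $\fa_j$ at the origin form a basis of $L$. Let $x_1,\dots,x_k$
be the corresponding coordinates. Each $\fa_j$ is now a standard simplex in its
own block of coordinates. The index $D$ of $\Z^k$ in $\Lambda_L$ divides the
volume of $\ff$. Thus $D\leq\mu$, and the forms $Dx_\nu$ are integral.

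The map $(y,x)\mapsto\sum y_jv_j+x$ identifies $c\ff$ with
$$
\Bigl\{(y,x)\in\R^r_{\geq0}\times L:\ \sum_jy_j=c,\ \ x\in\sum_jy_j\fa_j\Bigr\}.
$$
We call the simplex of all such $y$ the \emph{base}. The points $(y,x)$ with
$y\in\Z^r$ and $x\in\Lambda_L$ are lattice points, and we shall use no others.

We prove thinness by the following remark.

\begin{lemma}\label{lem:section}
Let $p$ be an affine map from the base to $L$, and let $S\subset L$ be a convex
set on which some nonzero integral form has width at most $A$. Suppose that
$x-p(y)\in K(S-S)$ for every vertex $(y,x)$ of a polytope $\fz$. Then $\fz$ is
$2KA$-thin.
\end{lemma}

\begin{proof}
The hypothesis extends by convexity to all points of $\fz$. Hence
$(\fz-\fz)\cap L\subseteq2K(S-S)$.
\end{proof}

For a polytope $\fq\subset L$, let $\fq^\circ=\conv(\Lambda_L\cap\inte\fq)$. Put
$n=d+1$ and define
$$
\fr_0=\{0\},\qquad\fr_{i+1}=\Bigl(\fr_i+n\sum_j\fa_j\Bigr)^\circ,\qquad
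\fq_y^i=\fr_i+\sum_j(y_j-in)\fa_j ,
$$
the last for $y\in\R^r$ with all $y_j\geq in$. Each $\fa_j$ has at most $n$
vertices, so $n\sum\fa_j$ has an interior lattice point. Therefore the $\fr_i$
are nonempty lattice polytopes. Moreover $\fr_i\subseteq in\sum\fa_j$. The slice
of $c\ff$ over $y$ is $\fq^0_y$.

\begin{lemma}\label{lem:peel}
If all $y_j\geq(i+1)n$, then $\fq^{i+1}_y\subset\inte\fq^i_y$. If moreover
$y\in\Z^r$, then $\fq_y^{i+1}=(\fq_y^i)^\circ$.
\end{lemma}

\begin{proof}
The first assertion follows from the definition of $\fr_{i+1}$. For integral $y$
it gives $\fq_y^{i+1}\subseteq(\fq_y^i)^\circ$. Conversely, let $x$ be an
interior lattice point of $\fr_i+\sum a_j\fa_j$, with integers $a_j\geq n$. Write
$x$ as a sum of relative interior points of the summands. Suppose $a_j>n$ for
some $j$. The $j$-th term is a positive combination of the vertices of $\fa_j$
with total coefficient $a_j$, so some vertex $v$ has a coefficient greater than
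$1$. Then $x-v$ is an interior lattice point of the same sum with $a_j$ replaced
by $a_j-1$. By induction, $x\in\fr_{i+1}+\sum(a_j-n)\fa_j$.
\end{proof}

\subsection{Triangulations of the base}

The vertices $E_j=ce_j$ of the base will be called \emph{corners}. Let $\Pi$ be
the simplex with vertices
$$
Y_j=\frac{c}{2r-1}\bigl(2(e_1+\dots+e_r)-e_j\bigr),\qquad j=1,\dots,r.
$$
It lies in the interior of the base. Let $z_1,\dots,z_r$ be the barycentric
coordinates of $\Pi$, so that $y_j=c(2-z_j)/(2r-1)$.

Give weight $1$ to the $E_j$ and weight $0$ to the $Y_j$. The point
$(2r-1)Y_j+E_j$ does not depend on $j$, so the $r$ lifted segments $[E_j,Y_j]$
pass through a common point. They are the diagonals of a polytope which is
combinatorially a cross-polytope. Its lower facets give a regular triangulation
of the base, whose maximal simplices are
\begin{equation}\label{eq:cross}
\conv\bigl(\{E_j:j\in J\}\cup\{Y_j:j\notin J\}\bigr),\qquad J\subsetneq\{1,\dots,r\}.
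\end{equation}

For $1\leq i\leq m$, cut $\Pi$ by the hyperplanes
$z_a+z_{a+1}+\dots+z_b\in2^{1-i}\Z$. This is the standard regular triangulation
of a simplex with edges divided into $2^{i-1}$ parts, see \cite{KKMS,HPPS}. Its
vertices are the points with coordinates $z_j\in2^{1-i}\Z$. We extend it to a
triangulation $\CB_i$ of the base, by joining the corners $E_j$, $j\in J$, to the
simplices in the face $\{z_j=0 \text{ for } j\in J\}$ of $\Pi$. The vertices of
$\CB_i$ which lie in $\Pi$ are called \emph{inner}. Let $\CB_0$ be the trivial
triangulation. We record the following properties.
\begin{enumerate}[\rm(B1)]
\item $\CB_1$ is the triangulation \eqref{eq:cross}. For $i\geq1$, $\CB_{i+1}$ is
a projective subdivision of $\CB_i$, and its new vertices are midpoints of
edges.
\item For $i\geq1$, every maximal simplex $\fb$ of $\CB_i$ has an inner vertex.
If $E_j$ is a corner of $\fb$, then $z_j=0$ at all the inner vertices of $\fb$.
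\item At two inner vertices of one simplex of $\CB_m$, the values of each $z_j$
differ by at most $2^{1-m}$.
\item All vertices of $\CB_m$ are in $\Z^r$. For $y\in\Pi$ we have
$c/(2r)\leq y_j\leq c$ and $y_j\geq2(m+1)n$.
\end{enumerate}
Property (B4) follows from the choice of $c_d$.

Let $\fb$ be a maximal simplex of some $\CB_{i'}$ with $i'\geq1$, and let
$1\leq i\leq m$. We denote by $\fz^i(\fb)$ the convex hull of the sets
$\{E_j\}\times c\fa_j$ and $\{y\}\times\fq^i_y$, where $E_j$ runs over the
corners of $\fb$ and $y$ over its inner vertices. The slices of $\fz^i(\fb)$
depend affinely on $y\in\fb$, in the sense of Minkowski sums. Over
$y\in\fb\cap\Pi$ the slice is $\fq_y^i$.

\subsection{The shells}

We refine the trivial subdivision of $c\ff$ in rounds $i=0,\dots,m-1$. After
round $i$, the maximal cells will be the polytopes $\fz^{i+1}(\fb)$, for $\fb$
maximal in $\CB_{i+1}$, together with pieces of certain \emph{shell cells}.

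When we refine by weights, each new maximal cell is cut out by an affine function
$g(y)+\la s,x\ra$. This function is at most equal to the weights on the old cell,
with equality at the vertices of the new cell. We call $s\in L^*$ the
\emph{slope} of the new cell.

\smallskip
\emph{Round $0$.} Give weight $1$ to the vertices of $c\ff$, and weight $0$ to
the vertices of the sets $\{Y_j\}\times\fq^1_{Y_j}$. The maximal cells of slope
zero are the $\fz^1(\fb)$, with $\fb$ maximal in $\CB_1$. The other maximal cells
are the shell cells of round $0$.

\smallskip
\emph{Round $i\geq1$.} This round consists of two refinements.

First, add the vertices of $\{y\}\times\fq^{i+1}_y$ for all inner vertices $y$ of
$\CB_i$. Give weight $0$ to these points and to the vertices of $c\ff$, and
weight $1$ to all the other vertices. Consider a maximal cell of slope zero in
$\fz^i(\fb)$. There are points of weight $0$ over every vertex of $\fb$, and the
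cell has a vertex over every vertex of $\fb$. So $g=0$, and the cell is
$\fz^{i+1}(\fb)$. The other maximal cells in the polytopes $\fz^i(\fb)$ are the
shell cells of round $i$.

Second, add the vertices of $\{y\}\times\fq^{i+1}_y$ for all inner vertices $y$
of $\CB_{i+1}$. Give each point $(y,x)$ the weight $\psi(y)$, where $\psi$
defines the projective subdivision $\CB_{i+1}$ of $\CB_i$. The slices of
$\fz^{i+1}(\fb)$ depend affinely on $y$. Hence this polytope is cut into the
polytopes $\fz^{i+1}(\fb')$, where $\fb'\subseteq\fb$ is maximal in $\CB_{i+1}$.

\begin{proposition}\label{prop:shell}
Let $\fz$ be a shell cell of round $i$.
\begin{enumerate}[\rm(a)]
\item $\fz$ is $A$-thin for a bounded $A$.
\item $\fz$ contains no point $(y,x)$ with $y\in\Pi$ and $x\in\inte\fq_y^{i+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $s\neq0$ be the slope of $\fz$, and let $\fb$ be the maximal simplex of
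$\CB_i$ over which $\fz$ lies. We write $\face_s\fq$ for the face of $\fq$ on
which $s$ is maximal. This operation commutes with Minkowski sums.

(a) Let $\bar y=(c,\dots,c)$, and consider the cap
$$
S=\Bigl\{x\in\fq^i_{\bar y}:\ \la s,x\ra\geq\max_{\fq^{i+1}_{\bar y}}s\Bigr\}.
$$
By Lemma~\ref{lem:peel}, $S$ is a convex body without interior lattice points. So
its lattice width is bounded. It contains $\face_s\fq^i_{\bar y}$ and
$\face_s\fq^{i+1}_{\bar y}$.

Choose $g_j\in\face_s\fa_j$ and $\rho\in\face_s\fr_i$. Let $p$ be the affine map
such that $p(E_j)=cg_j$ at the corners of $\fb$, and
\begin{equation}\label{eq:p}
p(y)=\rho+\sum_j(y_j-in)g_j\ \in\ \face_s\fq^i_y
\end{equation}
at its inner vertices. For $i=0$ this gives $p(y)=\sum y_jg_j$, so
\eqref{eq:p} holds at the points $Y_j$ too.

Let $(y,x)$ be a vertex of $\fz$. Suppose that $y$ is not a corner. The weights
are constant on the vertices of each of $\fq^i_y$ and $\fq^{i+1}_y$ that is used,
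so $x$ lies in $\face_s\fq^i_y$ or in $\face_s\fq_y^{i+1}$. The translation by
$\sum(c-y_j)g_j$ then takes both $x$ and $p(y)$ into $S$. Hence $x-p(y)\in S-S$.

Suppose that $y=E_j$. Then $x$ and $p(y)$ lie in $c\face_s\fa_j$. The set $S$
contains a translate of $(c-in)\face_s\fa_j$, and $c-in\geq c/2$. Hence
$x-p(y)\in2(S-S)$. We conclude by Lemma~\ref{lem:section}.

(b) Let $y\in\fb\cap\Pi$. The lower envelope of the weights which created $\fz$
vanishes on $\{y\}\times\fq^{i+1}_y$. The affine function of $\fz$ is thus
nonpositive on this slice, and vanishes at the points of the slice which belong
to $\fz$. Since $s\neq0$, these points are not interior to the slice.
\end{proof}

\subsection{Weights on the core}

It remains to subdivide the polytopes $\fz^m(\fb)$, where $\fb$ is maximal in
$\CB_m$. It is convenient to define the weights through their Legendre
transforms.

We give $L$ and $L^*$ the Euclidean norms of the coordinates $x_\nu$. Let
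$\kappa$ be the probability density on $L^*$ proportional to
$(1+|\xi|)^{-k-2}$, and let $\gamma=\int|\xi|\kappa(\xi)\,d\xi<\infty$. For a
polytope $\fq\subset L$ with support function $h_\fq$, and for $\theta>0$, put
$$
h_{\fq,\theta}(s)=\int_{L^*}h_\fq(s+\theta\xi)\,\kappa(\xi)\,d\xi .
$$
This is a convex function of $s$.

\begin{lemma}\label{lem:smooth}
Suppose that $\fq$ lies in the ball of radius $R$ about the origin.
\begin{enumerate}[\rm(a)]
\item $h_\fq\leq h_{\fq,\theta}\leq h_\fq+\gamma R\theta$.
\item The function $h_{\fq,\theta}$ is differentiable, and its gradient has
Lipschitz constant at most $R\|\nabla\kappa\|_1/\theta$.
\item If $\theta/2\leq\theta'\leq2\theta$, then
$2^{k+4}h_{\fq,\theta}-h_{\fq,\theta'}$ is convex.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $h_{\fq,\theta}$ is the convolution of the convex $R$-Lipschitz
function $h_\fq$ with the even density
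$\kappa_\theta(\eta)=\theta^{-k}\kappa(\eta/\theta)$. This gives (a) and (b).
Furthermore $\kappa_\theta(\eta)$ is a constant multiple of
$\theta^2(\theta+|\eta|)^{-k-2}$. Hence $2^{k+4}\kappa_\theta-\kappa_{\theta'}$
is nonnegative, which gives (c).
\end{proof}

For a convex function $u\colon L^*\to\R$ and $\delta\geq0$, recall the
approximate subdifferential
$$
\partial_\delta u(s)=\{x\in L:\ u(s')\geq u(s)+\la s'-s,x\ra-\delta\ \text{ for all }s'\in L^*\}.
$$
If $w(x)=\sup_s(\la s,x\ra-u(s))$ is the Legendre transform of $u$, this is the
set on which the convex function $w(x)+u(s)-\la s,x\ra$ is at most $\delta$. The
minimum of the latter function is $0$.

\begin{lemma}\label{lem:compare}
Let $u$ and $u'$ be convex, and let $K\geq1$. If $Ku-u'$ is convex, then
$\partial_\delta u'(s)$ is contained in a translate of $K\partial_\delta u(s)$.
\end{lemma}

\begin{proof}
Let $x_0$ be a subgradient of $Ku-u'$ at $s$. Then
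$$
x_0+\partial_\delta u'(s)\subseteq\partial_\delta(Ku)(s)
=K\partial_{\delta/K}u(s)\subseteq K\partial_\delta u(s).\qedhere
$$
\end{proof}

Put $\Theta=2^{2^{m-1}}$. For an inner vertex $y$ of $\CB_m$, let
\begin{equation}\label{eq:u}
\theta_j(y)=\Theta^{z_j(y)},\qquad
u_y=h_{\fr_m,\Theta}+\sum_{j=1}^r(y_j-mn)\,h_{\fa_j,\theta_j(y)} .
\end{equation}
By (B4), the coefficients $y_j-mn$ lie between $c/(4r)$ and $c$. Let $w_y$ be the
Legendre transform of $u_y$. By Lemma~\ref{lem:smooth}(a), $u_y$ differs from the
support function of $\fq^m_y$ by a bounded function of $s$. So $w_y$ is bounded
on $\fq^m_y$ and is $+\infty$ outside.

\smallskip
\emph{The last refinement.} For every inner vertex $y$ of $\CB_m$, add all the
points $(y,x)$ with $x\in\fq^m_y\cap\Lambda_L$, and give them the weights
$w_y(x)$. Give weight $0$ to all the other vertices.

\begin{proposition}\label{prop:core}
Every maximal cell $\fz$ of this refinement which lies in some $\fz^m(\fb)$ is
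$A$-thin for a bounded $A$.
\end{proposition}

\begin{proof}
Let $s$ be the slope of $\fz$, which may be zero. For an inner vertex $y$ of
$\fb$, put
$$
\delta_y=\min_{x\in\fq^m_y\cap\Lambda_L}\bigl(w_y(x)+u_y(s)-\la s,x\ra\bigr)\geq0.
$$
The vertices of $\fz$ over $y$ attain this minimum, so they lie in
$\partial_{\delta_y}u_y(s)$. The vertices of $\fz$ over a corner $E_j$ lie in
$c\face_s\fa_j$. Choose an inner vertex $y^*$ of $\fb$ for which $\delta_{y^*}$ is
largest, and set
$$
\delta=\max(\delta_{y^*},\gamma c),\qquad S=\partial_\delta u_{y^*}(s),\qquad K=4r\,2^{k+4}.
$$
The set $S$ is compact and convex. It has nonempty interior, because $\delta>0$
and $w_{y^*}$ is bounded on $\fq^m_{y^*}$.

\emph{Step 1: over each vertex of $\fb$, the vertices of $\fz$ lie in a translate
of $KS$.} Let $y$ be an inner vertex. By (B3), the ratio
$\theta_j(y)/\theta_j(y^*)$ lies between $1/2$ and $2$. By
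Lemma~\ref{lem:smooth}(c), the function $Ku_{y^*}-u_y$ is convex. Since
$\delta_y\leq\delta$, Lemma~\ref{lem:compare} applies.

Let $E_j$ be a corner of $\fb$. By (B2), $\theta_j(y^*)=1$. So
$Ku_{y^*}-ch_{\fa_j,1}$ is convex. For $x\in\face_s\fa_j$ and any $s'$,
Lemma~\ref{lem:smooth}(a) gives
$$
h_{\fa_j,1}(s')\geq\la s',x\ra=h_{\fa_j}(s)+\la s'-s,x\ra
\geq h_{\fa_j,1}(s)+\la s'-s,x\ra-\gamma .
$$
Thus $c\face_s\fa_j\subseteq\partial_{\gamma c}(ch_{\fa_j,1})(s)$, and
Lemma~\ref{lem:compare} applies again.

\emph{Step 2: $S$ has bounded lattice width.} Suppose that $\delta=\delta_{y^*}$.
The convex function $w_{y^*}(x)+u_{y^*}(s)-\la s,x\ra$ has minimum $0<\delta$, so
it is strictly less than $\delta$ in the interior of $S$. By the definition of
$\delta_{y^*}$, this interior contains no lattice point. The flatness theorem
applies.

Suppose now that $\delta=\gamma c$. Choose $j$ with $z_j(y^*)\geq1/r$, and a
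coordinate $x_\nu$ in the block of $\fa_j$. Consider
$\phi(\tau)=u_{y^*}(s+\tau x_\nu)$. The terms of \eqref{eq:u} coming from the
other simplices $\fa_{j'}$ do not depend on $\tau$. We have
$\theta_j(y^*)\geq\Theta^{1/r}$, and $\fr_m$ lies in the ball of radius
$rmn\leq rc$. By Lemma~\ref{lem:smooth}(b), $\phi'$ has Lipschitz constant
$M=A_1c\,\Theta^{-1/r}$, with $A_1$ bounded. For $x\in S$ and $\tau\in\R$ we get
$$
\tau x_\nu\leq\phi(\tau)-\phi(0)+\delta\leq\tau\phi'(0)+\tfrac12M\tau^2+\delta .
$$
Hence $|x_\nu-\phi'(0)|\leq\sqrt{2M\delta}$. So the integral form $Dx_\nu$ has
width at most $A_2\,\mu\,c\,\Theta^{-1/(2r)}$ on $S$, with $A_2$ bounded. Since
$r\leq d$ and $2^m\geq8d\log\mu$,
$$
\Theta^{1/(2r)}\geq2^{2^m/(8d)}\cdot2^{2^m/(8d)}\geq\mu\cdot\frac{2^m}{8d}.
$$
The width is therefore at most $8dc_dA_2$.

To conclude, choose a vertex $(y,p(y))$ of $\fz$ over each vertex $y$ of $\fb$,
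and extend $p$ to an affine map. By Steps 1 and 2, Lemma~\ref{lem:section}
applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cayley}]
After the last refinement, we triangulate without adding vertices. The result is
a regular lattice triangulation. Every point that we added lies over $\Pi$ and in
some $\fq^i_y$ with $i\geq1$, hence in the relative interior of $c\ff$. This
proves (1). Every maximal simplex $\fs$ lies in a shell cell or in a cell of
Proposition~\ref{prop:core}, so it is thin.

Let us bound the height. If $\fs\subseteq\fz^m(\fb)$, its vertices lie over the
vertices of $\fb$. Otherwise $\fs$ lies in a shell cell of some round $i$, over a
simplex $\fb$ of $\CB_i$. We claim that its vertices lie over vertices of
$\CB_{i+1}$. This is clear for the points present at the end of round $i$, and
for all points if $i=m-1$. If $i<m-1$, every point $(y,x)$ added later satisfies
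$x\in\fq^{i+2}_y\subset\inte\fq^{i+1}_y$, and is excluded by
Proposition~\ref{prop:shell}(b). This proves the claim. The vertices of
$\CB_{i+1}$ in $\fb$ have barycentric coordinates in $\frac12\Z$ if $i\geq1$, and
in $\frac1{2r-1}\Z$ if $i=0$. In all cases Lemma~\ref{lem:height}(a) bounds
$\hgt(\fs,L)$.
\end{proof}

\begin{example}
Let $\ff$ be the tetrahedron with vertices $(0,0,0)$, $(1,0,0)$, $(0,0,1)$ and
$(p,q,1)$, where $\gcd(p,q)=1$, and let $L$ be the horizontal plane. Here $\fa_1$
and $\fa_2$ are the two horizontal edges, and $D=q$. The slices of $c\ff$ are
rectangles in the coordinates $x_1,x_2$. The standard subdivision of $c\ff$
contains translates of $\ff$, so it gains nothing. A cell which contains the edge
$c\fa_1$ must instead be very short in the coordinate $x_2$, and a cell which
contains $c\fa_2$ very short in $x_1$. Along the segment $\Pi$, the ratio
$\theta_2/\theta_1$ passes from $\Theta$ to $\Theta^{-1}$, changing by a factor
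$4$ from one slice to the next. It is enough for $\Theta$ to be a fixed power of
$q$, and this is why $O(\log q)$ slices suffice.
\end{example}

\section{Lowering the dimension of the slicing spaces}

\subsection{Triangulations adapted to a linear subspace}

We say that a simplex $\fs$ is \emph{adapted} to $L\subseteq V_\fs$ if the
distinct images of its vertices modulo $L$ are affinely independent. Let us group
the vertices according to their images. Then $L$ is spanned by the edges inside
the groups. The support of $L$ is spanned by the groups with at least two
elements, so it is a simplex of the kind treated in Section~\ref{sec:cayley}.

\begin{lemma}\label{lem:adapted}
Let $\CU$ be a regular triangulation of $\Delta$ with rational vertices, and let
$L\subseteq V_\Delta$ be rational. Then $\CU$ has a regular refinement with
rational vertices, all of whose maximal cells are simplices adapted to $L$.
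\end{lemma}

\begin{proof}
Let $\pi$ be the projection along $L$. Cut $\pi(\Delta)$ by rational hyperplanes,
and triangulate without new vertices. In this way we find a regular rational
triangulation $\CB$ of $\pi(\Delta)$ such that the image of every simplex of $\CU$
is a union of simplices of $\CB$. The polytopes $\fs\cap\pi^{-1}(\fb)$, with
$\fs\in\CU$ and $\fb\in\CB$, form a regular rational refinement of $\CU$.

Let $x$ be a vertex of this refinement. Let $\fs$ and $\fb$ be the simplices
which contain $x$ and $\pi(x)$ in their relative interiors. Then
$\fs\cap\pi^{-1}(\fb)=\{x\}$, while $\pi(\fs)\supseteq\fb$. So $\fb$ is a point.
Thus vertices project to vertices, and it remains to triangulate without adding
any.
\end{proof}

\subsection{The reduction step}

\begin{definition}
A lattice complex of pure dimension $d$ has \emph{type} $(k,H,B)$ if every
$d$-simplex $\fs$ has a rational subspace $L_\fs\subseteq V_\fs$ with
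$$
\dim L_\fs\leq k,\qquad\hgt(\fs,L_\fs)\leq H,\qquad\br(\fs,L_\fs)\leq B.
$$
\end{definition}

\begin{theorem}[Reduction of the slicing spaces]\label{th:step}
Given $d$ and $H$, there are constants $C$ and $H'$ with the following property.
Let $X$ have type $(k,H,B)$ with $1\leq k\leq d$, and let its simplices have
volume at most $\mu$, where $\mu\geq2$. Then, for some $c\leq C\log\mu$, the
complex $cX$ has a projective lattice triangulation of type $(k-1,H',CcB)$. If
$k=1$ or $k=d$, one can take $c\leq C$.
\end{theorem}

\begin{proof}
In this proof, ``bounded'' and $O(\cdot)$ refer to constants which depend on $d$
and $H$. We replace $X$ by the barycentric subdivision of $(d+1)!\,X$, and let
each $d$-simplex inherit the space $L_\fs$ of the simplex which contains it. By
Lemma~\ref{lem:height}(b) the heights stay bounded, while $B$ and $\mu$ are
multiplied by bounded factors. So we may assume that $X$ is a colored simplicial
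complex, with coloring $\chi$.

\smallskip
\emph{Step 1: neighbors which disagree.} If $\dim L_\fs=k$, let $\ff_\fs$ be the
support of $L_\fs$. For a $d$-simplex $\fs'\supseteq\ff_\fs$, we may view $L_\fs$
as a subspace of $V_{\fs'}$. Call $\fs$ \emph{settled} if $\dim L_\fs<k$, or if
$L_\fs\not\subseteq L_{\fs'}$ for some such $\fs'$.

In the second case, $L_\fs\cap L_{\fs'}$ has dimension less than $k$. By
Lemma~\ref{lem:height}(c) it has bounded height in $\fs'$, hence in $\fs$, because
it is parallel to the common face $\ff_\fs$. It is cut out of $L_\fs$ by integral
forms of width at most $B$ on $\fs'$. By \eqref{eq:support}, these forms are at
most $B$ in absolute value on $(\fs-\fs)\cap L_\fs$. By Lemma~\ref{lem:cut}, its
breadth in $\fs$ is at most $(d+1)B$. Thus every settled simplex already has a
slicing space of the required kind.

Suppose that $\fs$ is not settled. Then every $d$-simplex $\fs'\supseteq\ff_\fs$
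has $L_{\fs'}=L_\fs$. So it has the same support, and it is not settled either.

Let $L^1,\dots,L^N$ be the $k$-dimensional subspaces of $V_\Delta$ of height at
most $H$. Their number is bounded. We say that an unsettled simplex $\fs$ has
\emph{class} $j$ if $\chi$ maps $L_\fs$ onto $L^j$. By the preceding paragraph,
all the $d$-simplices which contain $\ff_\fs$ have the same class as $\fs$.

\smallskip
\emph{Step 2: the dilation factor.} Let $\CU_0$ be the trivial triangulation of
$\Delta$. Using Lemma~\ref{lem:adapted}, choose successive regular refinements
$\CU_1,\dots,\CU_N$ such that the maximal simplices of $\CU_j$ are adapted to
$L^j$. These choices depend only on $d$, $k$ and $H$. Let $N_0$ be a common
denominator of the barycentric coordinates of all the vertices.

If $k=1$ or $k=d$, put $c=N_0$. In these two cases, the support of a
$k$-dimensional space in an adapted $d$-simplex consists of a single group.
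Otherwise put $c=N_0c_d2^m$, with $m$ minimal such that
$2^m\geq8d\log(N_0^d\mu)$. Then $c=O(\log\mu)$.

\smallskip
\emph{Step 3: one class at a time.} For $j=0,\dots,N$ we construct a projective
lattice triangulation $\CT_j$ of $cX$ with the following properties.
\begin{enumerate}[\rm(i)]
\item On $c\fs$, for every $\fs$ of class greater than $j$, it is the pull-back of
$\CU_j$ by $\chi$.
\item Every other $d$-simplex of $\CT_j$ has a slicing space of dimension less
than $k$, of bounded height and of breadth $O(cB)$.
\end{enumerate}
By Step 1 we can take $\CT_0=cX$. The triangulation $\CT_N$ will prove the
theorem. We pass from $\CT_{j-1}$ to $\CT_j$ by two refinements.

First, in the simplices of class at least $j$, add the points which correspond to
the vertices of $\CU_j$, with the weights which define $\CU_j$. Give weight $0$ to
all the other vertices, refine, and triangulate without new vertices. On the
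simplices of class at least $j$ we obtain the pull-back of $\CU_j$.

Let $\ft$ be one of the simplices in (ii) for $\CT_{j-1}$. A new point in $\ft$
lies in a face of $\ft$ which is the pull-back of a simplex of $\CU_{j-1}$. Its
barycentric coordinates in $\ft$ therefore have a bounded denominator. By
Lemma~\ref{lem:height}(b), the pieces of $\ft$ still satisfy (ii).

Second, let $\fs$ have class $j$, and let $\ft\subseteq c\fs$ be a $d$-simplex of
the current triangulation. It is adapted to $L=L_\fs$. Let $\ff$ be the support of
$L$ in $\ft$. The smallest face of $c\fs$ containing $\ff$ is parallel to $L$, so
it contains $c\ff_\fs$. By Step 1, every $d$-simplex $\ft'\supseteq\ff$ of the
current triangulation lies in a simplex of class $j$ with the same slicing space
$L$. The support of $L$ in $\ft'$ is again $\ff$. Consequently, the stars of the
various faces $\ff$ cover exactly the simplices of class $j$, and no two of them
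have a $d$-simplex in common.

Each $\ff$ is the dilate by $c/N_0$ of a lattice simplex of volume at most
$N_0^d\mu$. So Theorem~\ref{th:cayley} triangulates it. We normalize the weights
of this triangulation to vanish at the vertices of $\ff$, and we give weight $0$
to all the old vertices. Refine by these weights, for all $\ff$ at once. The new
points lie in the relative interiors of the faces $\ff$. Hence only the stars of
these faces are modified, and (i) holds.

A new $d$-simplex $\ft''$ is the join of a maximal simplex of the triangulation of
$\ff$ with a simplex of the link of $\ff$. By Theorem~\ref{th:cayley} and
\eqref{eq:support}, it is $A$-thin along $L$, and $\hgt(\ft'',L)\leq A$. Also
$\br(\ft'',L)\leq cB$. By Lemma~\ref{lem:cut}, the kernel in $L$ of the thin form
has dimension $k-1$, bounded height, and breadth at most $A+dcB$. This gives (ii).

The heights grow at each of the $N$ passages, but $N$ is bounded, so they stay
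bounded. The dilation by $c$ was made only once.
\end{proof}

\section{The dilation factor}

\subsection{Simplices of bounded volume}

We need the theorem of Knudsen, Mumford and Waterman in its original form, which
is stated for complexes \cite[Chapter~III, Theorem~4.1]{KKMS}: \emph{for every
lattice complex $X$ there is an integer $c\geq1$ such that $cX$ has a projective
unimodular triangulation.} The factor can be chosen independently of the number
of simplices.

\begin{lemma}\label{lem:bounded}
For all $d$ and $\mu$ there is one integer $c\geq1$ with the following property.
If $X$ is any lattice complex of dimension at most $d$ whose simplices have volume
at most $\mu$, then $cX$ has a projective unimodular triangulation.
\end{lemma}

\begin{proof}
After a barycentric subdivision of $(d+1)!\,X$, which multiplies $\mu$ by a
constant, we may assume that $X$ is colored.

Consider the pairs $(\Delta',\Lambda')$, where $\Delta'$ is a face of $\Delta$ and
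$\Lambda'$ is an affine lattice in its affine span, for which $\Delta'$ is a
lattice simplex of volume at most $\mu$. There are finitely many such pairs. The
restriction of a pair to a face is again such a pair. So they are the simplices of
a lattice complex $W$, which depends only on $d$ and $\mu$.

The coloring defines a continuous map $X\to W$, which takes each simplex
isomorphically, with its lattice, onto a simplex of $W$. Choose $c$ and a
projective unimodular triangulation of $cW$, and pull back the function which
defines it.
\end{proof}

\subsection{The polylogarithmic bound}

\begin{theorem}[Polylogarithmic dilation]\label{th:main}
For every $d\geq3$ there is a constant $C_d$ with the following property. Let
$\mu\geq16$, and let $X$ be a lattice complex of dimension at most $d$ whose
simplices have volume at most $\mu$. Then $cX$ has a projective unimodular
triangulation for some integer $c$ with
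\begin{equation}\label{eq:main}
1\leq c\leq C_d\,(\log\mu)^{d-2}(\log\log\mu)^{d-1}.
\end{equation}
In particular, if $\fp$ is a $d$-dimensional lattice polytope of volume at most
$\mu$, then $c\fp$ has a regular unimodular triangulation for some $c$ satisfying
\eqref{eq:main}.
\end{theorem}

\begin{proof}
Let $F(\mu)$ be the least number such that every $X$ as in the statement has a
suitable factor $c\leq F(\mu)$. It is finite by Lemma~\ref{lem:bounded}, and it is
nondecreasing in $\mu$.

We may assume that $X$ has pure dimension $d$. Indeed, we can replace each maximal
simplex of smaller dimension by an iterated pyramid of lattice height one over it,
with new apexes. This does not change volumes, and faces of unimodular simplices
are unimodular.

Taking $L_\fs=V_\fs$, we see that $X$ has type $(d,1,1)$. We apply
Theorem~\ref{th:step} for $k=d,d-1,\dots,1$. All heights are bounded in terms of
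$d$. A dilation by $c$ multiplies the bound on volumes by $c^d$, so its logarithm
remains $O(\log\mu)$. The first and last steps cost a constant factor, and each of
the $d-2$ others costs $O(\log\mu)$. After a total dilation $O((\log\mu)^{d-2})$,
we reach a projective lattice triangulation of type $(0,H,B)$ with
$B=O((\log\mu)^{d-2})$. Its simplices have volume at most $d!\,B^d$. Therefore
there is a constant $C\geq1$, depending only on $d$, such that
\begin{equation}\label{eq:rec}
F(\mu)\leq C(\log\mu)^{d-2}F(\mu'),\qquad\mu'=C(\log\mu)^{d^2}.
\end{equation}

Choose $\mu_0\geq16$ such that $\mu'\leq\mu/2$ and $C(\log\mu')^{d-1}\leq\log\mu$
for all $\mu\geq\mu_0$. By induction, \eqref{eq:rec} gives
$F(\mu)\leq F(\mu_0)(\log\mu)^{d-1}$ for all $\mu\geq16$. Using this estimate for
$F(\mu')$ in \eqref{eq:rec}, we obtain \eqref{eq:main}.

For a polytope $\fp$, take for $X$ any regular lattice triangulation of $\fp$.
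\end{proof}

\begin{remark}
By \cite[Corollary~8.9]{Sturmfels}, it follows that the $c$-th Veronese subring of
the Ehrhart ring of $\fp$ is generated in degree one and is defined by an ideal
with a squarefree initial ideal, for some $c$ satisfying \eqref{eq:main}.
\end{remark}

\subsection{Cones and semistable reduction}

The first consequence is a counterpart, without signs, of Barvinok's
decomposition. The quantity which is polylogarithmic is now the length of the
generators, and not the number of cones.

\begin{corollary}\label{cor:cones}
Let $d\geq3$ and $\mu\geq16$. Let $\fc\subset\R^d$ be the cone generated by
independent vectors $v_1,\dots,v_d\in\Z^d$ with $|\det(v_1,\dots,v_d)|\leq\mu$.
Then $\fc$ has a regular triangulation into unimodular cones whose primitive
generators $\sum t_iv_i$ all satisfy
$$
\sum_it_i\leq C_d\,(\log\mu)^{d-2}(\log\log\mu)^{d-1}.
$$
\end{corollary}

\begin{proof}
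Apply Theorem~\ref{th:main} to $\conv(0,v_1,\dots,v_d)$, and take the cones
spanned by the simplices which contain the vertex $0$. The directional derivative
at $0$ of the convex function of the triangulation shows that this fan is regular.
\end{proof}

Finally we return to the problem for which the theorem of \cite{KKMS} was devised.
We work over an algebraically closed field of characteristic zero. Let
$f\colon\mathcal X\to\mathcal C$ be a proper surjective morphism from a smooth
variety of dimension $d+1\geq4$ to a smooth curve. Suppose that $f$ is smooth away
from a point $0\in\mathcal C$, and that $f^{-1}(0)=\sum m_iD_i$ has strict normal
crossings. Let $\mu$ be the least common multiple of the $m_i$, and put
$\bar\mu=\max(\mu,16)$.

\begin{corollary}\label{cor:semistable}
There is a constant $C'_d$ and an integer
$$
\nu\leq C'_d\,\mu\,(\log\bar\mu)^{d-2}(\log\log\bar\mu)^{d-1}
$$
with the following property. After a base change ramified to order $\nu$ at $0$,
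the normalization of the pull-back of $\mathcal X$ has a projective modification
which is smooth near the special fiber, and whose special fiber is reduced with
normal crossings.
\end{corollary}

\begin{proof}
Attach to each connected component of an intersection $\bigcap_{i\in I}D_i$ the
simplex $\{x\in\R^I_{\geq0}:\sum m_ix_i=\mu\}$, with the lattice induced by
$\Z^I$. These simplices form a lattice complex $X$ of dimension at most $d$, and
their volumes are at most $\mu^{d+1}$. It is shown in
\cite[Chapter~II, \S3]{KKMS} that a projective unimodular triangulation of $cX$
yields a modification of the required kind, for $\nu=c\mu$. We take $c$ from
Theorem~\ref{th:main}.
\end{proof}

\end{document}
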